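\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand\LL{\mathcal{L}}
\newcommand\KK{\mathcal{K}}
\newcommand\uu{\mathbf{u}}
\newcommand\vv{\mathbf{v}}
\newcommand\fa{\mathfrak{a}}
\begin{document}

\title[Zeroes beyond Montgomery's range]{Small Gaps and Pair Correlation beyond Montgomery's Range for All but Very Few Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the generalized Riemann hypothesis, we study the zeroes of the Dirichlet $L$-functions to a single prime modulus $q$. For every $\epsilon>0$ there is a $\lambda<1/2$ such that, for all but $O(Q^\epsilon)$ primes $q\le Q$, a positive proportion of the gaps between these zeroes are at most $\lambda$ times the mean spacing. The Alternative Hypothesis can therefore hold for at most $Q^{o(1)}$ such moduli. For all but $O(Q^{1/3+\epsilon})$ of them we also prove the pair correlation formula of Bogomolny and Keating, with its off-diagonal term and a power saving, in a range of frequencies that extends past Montgomery's.
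\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the statistics of zeroes of $L$-functions just past the point where diagonal terms cease to determine them. Bogomolny and Keating \cite{BK} predicted the pair correlation of the Riemann zeroes with all of its lower order terms (see also \cite{CS}). Rodgers \cite{R} proved their formula, with a power saving, in Montgomery's range of frequencies $|\alpha|<1$, and pointed out that the off-diagonal part of the formula is invisible there. We go beyond this range for the family of characters to one prime modulus $q$. This family has as many members as its conductor, and so meets the same obstacle as $\zeta(s)$ at height $q$.

The generalized Riemann hypothesis (GRH) for Dirichlet $L$-functions is assumed throughout.

We write $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int e(-x\xi)f(x)\,dx$. The symbol $\lesssim$ has the meaning of $\ll$, and $X^{o(1)}$ denotes a quantity that is $O_\kappa(X^\kappa)$ for every $\kappa>0$. The letter $q$ denotes a prime. The non-trivial zeroes of $L(s,\chi)$ are $1/2+i\gamma$, counted with multiplicity, and $\gamma_1\le\gamma_2\le\cdots$ are the positive ordinates. At bounded height their mean spacing is $2\pi/\log q$.

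Montgomery's conjecture \cite{M} implies that arbitrarily small multiples of the mean spacing occur as gaps. For $\zeta(s)$, Bondarenko and Heap \cite{BH} and Durkan and Pearce-Crump \cite{DP} recently produced gaps below $\lambda$ times the mean for every $\lambda>1/2$, the latter authors with a positive proportion. The number $1/2$ is a real barrier. The \emph{Alternative Hypothesis} asserts that almost all normalized gaps lie within $o(1)$ of $\{\frac12,1,\frac32,\dots\}$, and Lagarias and Rodgers \cite{LR}, and independently Tao, showed that it is compatible with the known band-limited correlations of every order.

On average over moduli one can do better: the pair correlation is then known for $|\alpha|<2$ \cite{CLLR}. For an individual modulus the passage beyond $\alpha=1$ calls for the Hardy--Littlewood conjecture on prime pairs, with a power saving (compare \cite{FG}). The circle method on GRH supplies this for all but $X^{1/2+\epsilon}$ differences up to $X$ \cite{HL}, and so leaves about $Q^{1/2}$ moduli up to $Q$ in doubt. (The exponent $1/2$ has recently been obtained under a weaker hypothesis in \cite{LiLiu}.) Thinner sets of moduli have been treated when they have a special shape, such as the values of a polynomial \cite{BW}.

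Our first theorem brings the number of doubtful moduli for the gap problem down to $Q^{\epsilon}$.

\begin{thm}\label{gaps}
For every $\epsilon>0$ there are $\lambda<1/2$ and $c>0$ such that, for all but $O_\epsilon(Q^\epsilon)$ primes $q\le Q$,
$$
\sum_{\substack{\chi\bmod q\\ \chi\ne\chi_0}}\#\Big\{j:\ \gamma_{j+1}\le1,\ \ \gamma_{j+1}-\gamma_j\le\lambda\frac{2\pi}{\log q}\Big\}\ \ge\ c\,q\log q.
$$
\end{thm}

\textit{Remark:} The family has about $q\log q/2\pi$ ordinates in $(0,1]$. Thus any sequence of primes along which the Alternative Hypothesis holds for these ordinates has only $Q^{o(1)}$ terms up to $Q$. As in \cite{BH,DP}, a multiple zero counts as a gap of length zero.

With a larger exceptional set we obtain the pair correlation itself. For $\fa\in\{0,1\}$ put
$$
\Gamma_\fa(z)=\pi^{\frac12-z}\frac{\Gamma(\frac{z+\fa}2)}{\Gamma(\frac{1-z+\fa}2)},\qquad
\Psi_\fa(\nu)=q^{-i\nu}\Gamma_\fa(\tfrac12-i\nu),\qquad \Omega_\fa=i\frac{\Psi_\fa'}{\Psi_\fa},
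$$
and let
$$
A(s)=\prod_p\Big(1-\frac{(1-p^{-s})^2}{(p-1)^2}\Big),\qquad B(s)=\sum_p\frac{\log^2p}{(p^{1+s}-1)^2}.
$$
With $u=\nu_1-\nu_2$, the Bogomolny--Keating density for our family is
\begin{align*}
\mathcal R_q(\nu_1,\nu_2)=\frac1{8\pi^2}\sum_{\fa}\bigg(&\Omega_\fa(\nu_1)\Omega_\fa(\nu_2)+2\Re\Big[\Big(\frac{\zeta'}{\zeta}\Big)'(1+iu)-B(iu)\Big]\\
&+2\Re\Big[\frac{\Psi_\fa(\nu_1)}{\Psi_\fa(\nu_2)}\zeta(1-iu)\zeta(1+iu)A(iu)\Big]\bigg).
\end{align*}
The poles at $u=0$ cancel, because $A(s)=1+O(s^2)$.

\begin{thm}\label{pair}
Fix $0<\epsilon<1/10$ and a function $r$ with $\hat r$ smooth and compactly supported, and let $\delta=\epsilon/40$. For all but $O(Q^{1/3+\epsilon})$ primes $q\in(Q,2Q]$,
\begin{align*}
&\frac1{q-1}\sum_{\chi\ne\chi_0}\sum_{\gamma\ne\gamma'}r(\gamma)\overline{r(\gamma')}\,Q^{i\alpha(\gamma-\gamma')}\\
&\qquad=\iint_{\mathbb R^2}r(\nu_1)\overline{r(\nu_2)}\,Q^{i\alpha(\nu_1-\nu_2)}\mathcal R_q(\nu_1,\nu_2)\,d\nu_1d\nu_2+O(Q^{-\delta}),
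\end{align*}
uniformly for $1/2\le\alpha\le1+\delta$. Here $\gamma\neq\gamma'$ are distinct entries in the list of ordinates of $L(s,\chi)$.
\end{thm}

\textit{Remark:} For fixed $\alpha>1$ the double integral is smaller than a negative power of $Q$. This is Montgomery's prediction $F(\alpha)\sim1$, where the Alternative Hypothesis would give $2-\alpha$.

\textit{Remark:} We do not remove the exceptional sets. Neither theorem says anything about a prescribed modulus, or about $\zeta(s)$.

\section{The explicit formula and a plan of the proofs}

From now on $Q$ is large, $Q<q\le2Q$, and $\LL=\log Q$. We use Weil's formula in the following form (see \cite[Chapter 12]{MV}).

\begin{thm}[The explicit formula]\label{explicit}
Let $r(\nu)=\int\check r(y)e^{i\nu y}dy$ with $\check r$ smooth and compactly supported. If $\chi\neq\chi_0$ is a character modulo $q$ and $\chi(-1)=(-1)^\fa$, then
$$
\sum_\gamma r(\gamma)=\int r(\nu)\frac{\Omega_\fa(\nu)}{2\pi}d\nu-\sum_n\frac{\Lambda(n)}{\sqrt n}\big(\chi(n)\check r(\log n)+\bar\chi(n)\check r(-\log n)\big).
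$$
\end{thm}

We also need two standard consequences of GRH. For the same $\chi$ and $0<y\le2$, the Hadamard product gives
\begin{equation}\label{had}
\Re\frac{L'}{L}(\tfrac12+y+it,\chi)=\sum_\gamma\frac{y}{y^2+(t-\gamma)^2}-\frac{\LL}2+O(\log(2+|t|)).
\end{equation}
Next, for fixed $\phi\in C_c^\infty(0,\infty)$ supported in $[x_0,\infty)$, define
$$
D_\phi(s)=D_\phi(s,\chi)=\sum_p\frac{\log p}{\LL}\,\phi\Big(\frac{\log p}{\LL}\Big)\frac{\chi(p)}{p^s}.
$$
For any character of modulus at most $Q^2$, and $1/2\le\Re s\le2$,
\begin{equation}\label{pnt}
D_\phi(s,\chi)=\mathbf 1_{\chi=\chi_0}\int\phi(x)Q^{(1-s)x}dx+O\big(Q^{(1/2-\Re s)x_0}(Q|s|)^{o(1)}\big).
\end{equation}

\textit{A plan of the proofs:} The mean square over $\chi$ of a Dirichlet polynomial of length $Q^{1+\delta}$ has off-diagonal terms, which are correlations of its coefficients at the shifts $qj$, $0<|j|\lesssim Q^\delta$. Many bad moduli would thus give a large set $\KK$ of bad shifts, of unknown structure. Lemma \ref{dilation}, the main step, shows that if the coefficients form a convolution with a factor of length $P$, and $|\KK|$ is somewhat larger than $P$, then $\KK$ can be traded for an arithmetic progression of length about $P$. Along a progression GRH gives a sharp bound (Lemma \ref{variance}).

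For the primes we can only arrange $P\lesssim X^{1/3}$. This leads to Lemma \ref{primes} and Theorem \ref{pair}. For Theorem \ref{gaps} we are free to design the polynomial. We detect gaps as in \cite{BH,DP}, by testing a quotient of shifted $L$-functions against a M\"obius polynomial, and as in \cite{DP} we remove small primes to obtain a positive proportion. A polynomial of length $Q$ reaches $\lambda=1/2$ exactly. We add terms beyond $Q$ which have a prime factor near $Q^{20\delta}$ and mean value zero. Lemma \ref{short} controls their correlations, and Lemma \ref{choice} shows that they push $\lambda$ below $1/2$.

\section{Lemmata}

For a finitely supported sequence $f$ let $S_f(\theta)=\sum f(n)e(n\theta)$. All norms are $\ell^2$ or $L^2(\mathbb R/\mathbb Z)$ norms. Put $\Phi_N(\theta)=|\frac1N\sum_{j=1}^Ne(j\theta)|^2$, so that
$$
\int_0^1|S_f(\theta)|^2\Phi_N(g\theta)\,d\theta=\sum_{n\in\mathbb Z}\Big|\frac1N\sum_{j=1}^Nf(n+jg)\Big|^2.
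$$
By a \emph{weight} attached to a set $\KK$ of $K$ integers we mean a function
$$
w(\theta)=\Big|\frac1K\sum_{k\in\KK}c_ke(k\theta)\Big|^2,\qquad|c_k|=1.
$$
Given bounded $U$ and $V$, a suitable choice of the $c_k$ and Cauchy--Schwarz give a weight with
\begin{equation}\label{dual}
\sum_{k\in\KK}\Big|\int_0^1U(\theta)\overline{V(\theta)}e(k\theta)\,d\theta\Big|\le K\|V\|\Big(\int_0^1|U|^2w\Big)^{1/2}.
\end{equation}

\begin{lem}\label{dilation}
Let $w$ be a weight attached to a set $\KK\subset[-X,X]$ of $K$ integers. Let $1\le P\le X$, $N=\lceil4P\rceil$, and let $f=f_1*f_2$ be a Dirichlet convolution with $|f_1|\le1$ supported on $(P,2P]$. Then for every bounded $U$,
$$
\Big|\int_0^1S_f\overline Uw\Big|^2\lesssim X^{o(1)}P\|f_2\|^2\Big(\frac PK\|U\|^2+\max_{1\le g\le2X/P}\int_0^1|U(\theta)|^2\Phi_N(g\theta)\,d\theta\Big).
$$
\end{lem}

\begin{proof}
Let $m$ run over the integers in $(P,2P]$, and set
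$$
\tilde w(\theta)=\sum_m\frac1m\sum_{j\bmod m}w\Big(\frac{\theta+j}m\Big)=\frac1{K^2}\sum_m\ \sum_{k\equiv k'\bmod m}c_k\overline{c_{k'}}\,e\Big(\frac{k-k'}m\theta\Big).
$$
This is a non-negative, non-zero trigonometric polynomial $\sum_g\tilde w_ge(g\theta)$ of degree at most $2X/P$. The pairs $k=k'$ give $\tilde w_0\lesssim P/K$, and the divisor bound gives $\sum_{g\ne0}|\tilde w_g|\le X^{o(1)}$. For any periodic $H\ge0$ we have $\sum_m\int H(m\theta)w(\theta)d\theta=\int H\tilde w$.

Now $|S_f(\theta)|\le\sum_m|S_{f_2}(m\theta)|$ and $w\le1$. By Cauchy--Schwarz,
$$
\Big|\int S_f\overline Uw\Big|^2\le\Big(\sum_m\int\frac{|S_{f_2}(m\theta)|^2}{\tilde w(m\theta)}w(\theta)\,d\theta\Big)\Big(\int|U(\theta)|^2\sum_m\tilde w(m\theta)\,d\theta\Big).
$$
The first factor equals $\|f_2\|^2$. In the second, positivity gives
$$
\sum_m\tilde w(m\theta)\le2\sum_{|n|<N}\Big(1-\frac{|n|}N\Big)\tilde w(n\theta)=2N\sum_g\tilde w_g\Phi_N(g\theta),
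$$
and the lemma follows.
\end{proof}

\textit{Remark:} The use of a small factor to force the large frequencies of a sum to be nearly invariant under dilation is familiar from the work of Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}.

\begin{lem}\label{variance}
Let $f$ be supported on $[1,X]$, and let $g,N$ be positive integers with $gN\lesssim X$. Suppose that for every $\chi\bmod g$ and real $\tau$,
$$
\Big|\sum_nf(n)\chi(n)n^{-1/2-i\tau}\Big|\le\big(X(1+|\tau|)\big)^{o(1)}\Big(1+\frac{Z_\chi}{1+|\tau|}\Big),
$$
where $Z_{\chi_0}=Z$ and $Z_\chi=0$ otherwise. Then
$$
\sum_{(n,g)=1}\Big|\frac1N\sum_{j=1}^Nf(n+jg)\Big|^2\lesssim X^{o(1)}\Big(\frac XN+Z^2\Big).
$$
\end{lem}

\begin{proof}
We follow Saffari and Vaughan \cite{SV}. Put $Y=gN$ and $T_\chi(x)=\sum_{n\le x}f(n)\chi(n)$. By orthogonality the left hand side is
$$
\frac1{N^2g\varphi(g)}\sum_\chi\int_{\mathbb R}|T_\chi(x+Y)-T_\chi(x)|^2dx,
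$$
so it suffices to bound each integral by $X^{o(1)}(XY+Z_\chi^2Y^2)$. Plancherel's theorem for the Mellin transform gives, for $1/X\lesssim v\lesssim1$,
\begin{align*}
\int_0^\infty|T_\chi(x)|^2\frac{dx}{x^2}&\lesssim X^{o(1)}(1+Z_\chi^2),\\
\int_0^\infty|T_\chi(xe^v)-T_\chi(x)|^2\frac{dx}{x^2}&\lesssim X^{o(1)}(v+Z_\chi^2v^2).
\end{align*}
The first bound handles $x\le Y$. On a range $X'\le x\le2X'$ with $Y\le X'\le X$, compare both $T_\chi(x)$ and $T_\chi(x+Y)$ with $T_\chi(x+y)$ and average over $2Y\le y\le3Y$. The range then contributes
$$
\lesssim\frac1Y\int_{X'}^{3X'}\!\!\int_Y^{3Y}|T_\chi(x+y)-T_\chi(x)|^2dy\,dx\lesssim\max_{v\asymp Y/X'}\int_{X'}^{3X'}|T_\chi(xe^v)-T_\chi(x)|^2dx,
$$
and the second bound applies.
\end{proof}

We apply these lemmas first to the primes. Let $\mathfrak S(k)=\sum_l\mu^2(l)\varphi(l)^{-2}c_l(k)$ be the singular series, where $c_l$ is Ramanujan's sum. For fixed $W\in C_c^\infty(0,\infty)$ and $k\neq0$ put
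$$
E(k)=\sum_n\Lambda(n)\Lambda(n+k)W\big(\tfrac nX\big)\overline{W\big(\tfrac{n+k}X\big)}-\mathfrak S(k)\int W\big(\tfrac xX\big)\overline{W\big(\tfrac{x+k}X\big)}dx.
$$

\begin{lem}\label{primes}
Fix $0<\eta\le1/20$. If $\KK$ is any set of $K\ge X^{1/3+\eta}$ non-zero integers of size $O(X)$, then $\sum_{k\in\KK}|E(k)|\lesssim KX^{1-\eta/4+o(1)}$.
\end{lem}

\begin{proof}
Let $S(\theta)=\sum\Lambda(n)W(n/X)e(n\theta)$ and $R=X^\eta$. The major arcs are $|\theta-b/l|\le R/X$ with $l\le R$ and $(b,l)=1$, and $\mathfrak m$ is their complement. On the major arcs GRH gives
$$
S(b/l+\beta)=\frac{\mu(l)}{\varphi(l)}X\hat W(-X\beta)+O(X^{1/2+o(1)}R^2).
$$
The terms $l>R$ of $\mathfrak S(k)$ are $O(X^{o(1)}/R)$ in total. Hence the major arcs produce the integral in $E(k)$, multiplied by $\mathfrak S(k)$, with error $O(X^{1+o(1)}/R)$. Put $U=S\mathbf 1_{\mathfrak m}$. By \eqref{dual} it remains to prove, for every weight attached to $\KK$, that
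\begin{equation}\label{minor}
\int_0^1S\overline Uw\lesssim X^{1-\eta/2+o(1)}.
\end{equation}

Heath-Brown's identity \cite{HB} states that for $n\le z^3$,
$$
\Lambda(n)=\sum_{j=1}^3(-1)^{j-1}\binom3j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\m_i\le z}}\mu(m_1)\cdots\mu(m_j)\log n_1.
$$
Insert this into the factor $S$ of \eqref{minor}, with $z\asymp X^{1/3}$, and confine each variable to a dyadic interval by a smooth partition of unity. In each of the $X^{o(1)}$ pieces let $(P,2P]$ be the largest of the intervals, so that $P\gtrsim X^{1/6}$.

\emph{Suppose $P\le z$.} Remove $W$ from the piece by Mellin inversion and apply Lemma \ref{dilation}. The square of the contribution to \eqref{minor} is
$$
\lesssim X^{1+o(1)}\Big(X^{1-\eta}+\max_g\int_{\mathfrak m}|S|^2\Phi_N(g\theta)\,d\theta\Big).
$$
Given $g$, write $\Lambda(n)W(n/X)=f(n)+f^\sharp(n)+f^\flat(n)$, where
$$
f^\sharp(n)=\frac g{\varphi(g)}\mathbf 1_{(n,g)=1}W(n/X),\qquad f^\flat(n)=\mathbf 1_{(n,g)>1}\Lambda(n)W(n/X).
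$$
Clearly $\|f^\flat\|\le X^{o(1)}$. For every $\chi\bmod g$ the function $-\frac{L'}L(s,\chi)-\frac g{\varphi(g)}L(s,\chi)$ is regular at $s=1$. So on GRH $f$ satisfies the hypothesis of Lemma \ref{variance} with $Z=0$, and it contributes $X^{1+o(1)}/N$ to the integral. In $f^\sharp$ write $\mathbf 1_{(n,g)=1}=\sum_{d|g}\mu(d)\mathbf 1_{d|n}$. The terms $d\le R$ are negligible on $\mathfrak m$ by Poisson summation, and the others have squared norm at most $X^{1+o(1)}/R$. This gives \eqref{minor} for the piece.

\emph{Suppose $P>z$.} The largest variable is then one of the $n_i$, and is smoothly weighted. The product $d$ of the others satisfies $d\asymp D\lesssim X^{2/3}$. By Poisson summation the piece is, up to a negligible error, at most $X^{1+o(1)}/D$ times the number of pairs $(b,d)$ with $|\theta-b/d|\le X^{-1+o(1)}$. A reduced fraction with denominator $l$ arises from $O(D/l)$ pairs, and $U$ vanishes near it if $l\le R$. The contribution is therefore at most
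$$
X^{o(1)}\max_{\beta}\ \max_{R\le Y\lesssim D}\ \frac1Y\sum_{Y<l\le2Y}\ \sum_{\substack{b\bmod l\\(b,l)=1}}(|S|w)(b/l+\beta).
$$
Over these points the sum of $|S|^2$ is at most $(X+Y^2)X^{1+o(1)}$, by the large sieve. The sum of $w^2\le w$ is at most
$$
\sum_{Y<l\le2Y}\frac l{K^2}\#\{(k,k'):k\equiv k'\bmod l\}\lesssim\frac{Y^2}K+YX^{o(1)}.
$$
By Cauchy--Schwarz the contribution is at most
$$
X^{1+o(1)}\Big(\frac1K+\frac1Y+\frac{Y^2}{XK}+\frac YX\Big)^{1/2}\lesssim X^{1-\eta/2+o(1)}.
$$
\end{proof}

The remaining lemmas serve Theorem \ref{gaps}. Fix $0<\delta\le10^{-3}$. Choose smooth non-zero functions $\phi,\psi\ge0$ compactly supported in
$$
(20\delta,\ 20\delta+\tfrac\delta{10})\quad\text{and}\quad(\tfrac12-10\delta,\ \tfrac12-10\delta+\tfrac\delta{10})
$$
respectively. With $\psi*\psi$ the convolution on $\mathbb R$, define
$$
G(s)=D_\phi(s)\big(D_{\psi*\psi}(s)-D_\psi(s)^2\big)=\sum_nG_n\chi(n)n^{-s}.
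$$
The $G_n$ are bounded. They are supported on integers $Q<n<Q^{1+3\delta/10}$ whose prime factors all lie in $(Q^{20\delta},Q)$. The main terms of \eqref{pnt} cancel exactly in the bracket, and it follows that
\begin{align}
Q^{1/2}|G(s,\chi)|&\lesssim(Q|s|)^{o(1)}\big(1+\mathbf 1_{\chi=\chi_0}Q^{1/3}/|s|\big)&&(1\le\Re s\le2),\label{G1}\\
|G(s,\chi_0)|&\lesssim Q^{1/3}|s|&&(\tfrac12\le\Re s\le1).\label{G2}
\end{align}

\begin{lem}\label{short}
Let $X=Q^{1+\delta}$, let $\KK\subset[-X,X]$ be a set of at most $Q^{40\delta}$ integers, and let $1/2\le\Re s\le1$. For every finitely supported sequence $f'$,
$$
\sum_{k\in\KK}\Big|\sum_nG_nn^{-s}\,\overline{f'(n+k)}\Big|\lesssim|s|\,Q^{36\delta}\|f'\|.
$$
\end{lem}

\begin{proof}
Let $K=|\KK|$ and $f(n)=Q^{1/2}G_nn^{-s}$. Then $f$ is bounded and $\|f\|^2\lesssim Q$. A dyadic decomposition of $D_\phi$ writes $f$ as a sum of $O(\LL)$ convolutions as in Lemma \ref{dilation}, with $Q^{20\delta}\le P\le Q^{21\delta}$ and $P\|f_2\|^2\lesssim Q$.

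Consider $\int|S_f|^2\Phi_N(g\theta)d\theta$ for $g\le 2X/P$. The residue classes not coprime to $g$ contribute at most $\sum_{(n,g)>1}|f(n)|^2\lesssim XQ^{-20\delta}$, since $g$ has $O(1)$ prime factors above $Q^{20\delta}$. For the other classes, \eqref{G1} shows that Lemma \ref{variance} applies to $|s|^{-2}f$ with $Z=Q^{1/3}$. The integral is thus at most $|s|^4Q^{1-19\delta+o(1)}$. Lemma \ref{dilation} with $U=S_f$ now gives
$$
\Big(\int|S_f|^2w\Big)^2\lesssim|s|^4Q^{2+o(1)}\Big(\frac{Q^{21\delta}}K+Q^{-19\delta}\Big)\lesssim\frac{|s|^4Q^{2+21\delta+o(1)}}K.
$$
By \eqref{dual} the sum in the lemma is at most $|s|K^{3/4}Q^{21\delta/4+o(1)}\|f'\|$, which suffices.
\end{proof}

The next lemma is proved by Selberg's method. Compare \cite{R2} for $\zeta(s)$.

\begin{lem}\label{moments}
Fix $0<a\le1$, $J\ge1$ and $\phi_0\in C_c^\infty(0,\infty)$. There is a constant $C$ such that, for all $s=1/2+a/\LL+it$,
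$$
\frac1q\sum_{\chi\ne\chi_0}\Big(\exp\Big(\frac J\LL\Big|\frac{L'}L(s,\chi)\Big|\Big)+|D_{\phi_0}(s,\chi)|^J\Big)\lesssim(1+|t|)^C.
$$
\end{lem}

\begin{proof}
For an integer $1\le k\le\LL/2$ let $x=Q^{1/2k}$, $y=2/\log x=4k/\LL$ and $s'=1/2+y+it$. Selberg's identity \cite{S} reads
$$
\frac{L'}L(s',\chi)=-P_k+\frac1{\log x}\sum_\rho\frac{x^{\rho-s'}-x^{2(\rho-s')}}{(s'-\rho)^2}+O(1),\qquad P_k=\sum_{n\le x^2}\frac{\Lambda_x(n)\chi(n)}{n^{s'}},
$$
where $0\le\Lambda_x\le\Lambda$ and $\rho=1/2+i\gamma$. The term containing the zeroes is at most half of $Z=\sum_\rho y/|s'-\rho|^2$. With \eqref{had} this bounds both $Z$ and $|\frac{L'}L(s')|$ by $O(|P_k|+\LL+\log(2+|t|))$. Since $|s-\rho|\ge\frac a{4k}|s'-\rho|$, the partial fraction expansion gives $|\frac{L'}L(s)-\frac{L'}L(s')|\lesssim kZ+1$. Hence
$$
\frac1\LL\Big|\frac{L'}L(s,\chi)\Big|\lesssim k+\log(2+|t|)\qquad\text{unless }|P_k|>\LL.
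$$
As $x^{2k}<q$, orthogonality, applied to primes and to prime squares separately, shows that $|P_k|^{2k}$ has mean at most $(C_1k\log^2x)^k$. So $|P_k|>\LL$ for a proportion at most $(C_1/k)^k$ of the characters, and for none when $k=\lfloor\LL/2\rfloor$. Summing over $k$ bounds the exponential moment. The bound for $D_{\phi_0}$ follows from
$$
D_{\phi_0}(s)=-\frac1\LL\int\hat\phi_0(\xi)\frac{L'}L\Big(s-\frac{2\pi i\xi}\LL,\chi\Big)d\xi+O(1).
$$
\end{proof}

For $0<\eta<\delta/2$, a \emph{configuration} is a finite subset $\uu$ of $(\eta,2)$, and $|\uu|$ is the sum of its elements. We give configurations the finite measure $d\uu=\sum_{j\ge0}\frac1{j!}\prod_{i\le j}\frac{du_i}{u_i}$. A squarefree $n$ with prime factors in $(Q^\eta,Q^2)$ has the configuration $\uu(n)=\{\log p/\LL:p|n\}$.

For squarefree $n$ we have $G_n=\mu(n)b(\uu(n))$, where $b\ge0$ is smooth, non-zero and independent of $Q$. It lives on configurations of two or three elements, all above $20\delta$, with $1<|\uu|<1+\delta/2$. We scale $\phi$ so that $b\le1$. Let $\uu^-$ consist of the elements of $\uu$ below $\delta$, and $\uu^+$ of the rest.

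\begin{lem}\label{choice}
There are $\eta,a>0$, $0<\lambda<1/2$ and real functions $F_0,F_1$ on configurations with the following properties. On each $(\eta,2)^j$ they are smooth, and compactly supported in $|\uu|<1$ and $|\uu|<\delta/2$ respectively. If $F(\uu)=F_0(\uu)+F_1(\uu^-)b(\uu^+)$, then
$$
\mathcal B=\int F(\uu)e^{-2a|\uu|}\sum_{\vv\subset\uu}F(\uu\setminus\vv)\prod_{x\in\vv}(e(\lambda x)-1)\,d\uu
$$
satisfies $\Im(e^{i\pi\lambda}\mathcal B)<0$.
\end{lem}

\begin{proof}
By dominated convergence it suffices to find $\eta$ for which the inequality holds when $a=0$, $\lambda=1/2$, and $F_0,F_1$ are the indicators of $|\uu|<1$ and $|\uu|<\delta/2$.

If $|\uu|<1$, the inner sum is $e(\lambda|\uu|)$. Suppose instead that $F_1(\uu^-)b(\uu^+)>0$. Then $F(\uu\setminus\vv)=b(\uu^+)$ for $\vv\subset\uu^-$. For all other $\vv$ we have $|\uu\setminus\vv|<1$, so $F(\uu\setminus\vv)=1$. The inner sum is therefore $e(\lambda|\uu|)-(1-b(\uu^+))e(\lambda|\uu^-|)$. After multiplication by $e^{i\pi\lambda}=i$ its imaginary part is
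$$
\cos\pi|\uu|-(1-b(\uu^+))\cos\pi|\uu^-|\le-\tfrac12.
$$
Consequently
$$
\Im(i\mathcal B)\le\int_{|\uu|<1}\cos\pi|\uu|\,d\uu-\frac12\int_{|\uu|<\delta/2}d\uu\int b(\uu)\,d\uu.
$$
On $[0,2)$ the image of $d\uu$ under $\uu\mapsto|\uu|$ is a unit mass at $0$ plus $\eta^{-1}\omega(x/\eta)dx$, where $\omega$ is Buchstab's function, extended by zero to $(0,1)$. It is bounded and has a positive limit $\omega_\infty$ \cite[Section 7.2]{MV}. As $\eta\to0$, the right hand side multiplied by $\eta$ tends to
$$
\omega_\infty\Big(\int_0^1\cos\pi x\,dx-\frac\delta4\int b(\uu)\,d\uu\Big)<0.
$$
\end{proof}

\section{Proof of Theorem \ref{gaps} and Theorem \ref{pair}}

\begin{proof}[Proof of Theorem \ref{gaps}]
Take $\delta=\min(\epsilon/40,10^{-3})$ and the data of Lemma \ref{choice}, with $a\le1$. Put $h=2\pi\lambda/\LL$, $X=Q^{1+\delta}$ and $s=1/2+a/\LL+it$. Let $M=M_0+M_1G$, where
$$
M_i(s)=\sum_{j\ge0}\frac{(-1)^j}{j!}\sum_{p_1,\dots,p_j}F_i\Big(\frac{\log p_1}\LL,\dots,\frac{\log p_j}\LL\Big)\frac{\chi(p_1\cdots p_j)}{(p_1\cdots p_j)^s}.
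$$
Fix $\sigma_0\ge0$ of mass $1$ with $\hat\sigma_0$ smooth and compactly supported. Let $\sigma(t)=T\sigma_0(T(t-\frac12))$, with a constant $T\ge1$ to be chosen, and write
$$
\langle\,\cdots\rangle=\frac1{q-1}\sum_{\chi\ne\chi_0}\int\sigma(t)\cdots dt,\qquad\Xi=\frac{L(s+ih,\chi)}{L(s,\chi)}|M(s+ih)|^2.
$$
The quotient is $e^V$, where $V=i\int_0^h\frac{L'}L(s+iy,\chi)dy$. By Fourier inversion $M_0$ and $M_1$ are finite sums of integrals, against Schwartz functions, of products $\prod_iD_{\phi_0}(s-2\pi i\xi_i/\LL)$, where $x\phi_0(x)=1$ on $[\eta,2]$. So Lemma \ref{moments} and the inequalities of Jensen and H\"older give
\begin{equation}\label{L2}
\langle|\Xi|^2\rangle\lesssim1,\qquad\text{uniformly in }T.
\end{equation}

\emph{The mean value.} We claim that $\langle\Xi\rangle=\mathcal B+o(1)$ for all but $Q^{40\delta}$ primes in $(Q,2Q]$. Write
$$
M(s+ih)=\sum_nc(n)\chi(n)n^{-s},\qquad e^VM(s+ih)=\sum_m\tilde c(m)\chi(m)m^{-s},
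$$
the second series converging for $\Re s>1$. The coefficients are divisor-bounded and do not depend on $q$. Move the $t$-integral to $\Im t=-1$ and expand. The pair $(m,n)$ carries the factor $\int\sigma(t)(n/m)^{it}dt$, which vanishes unless $m\asymp n$. We may therefore restrict to $m\le X$ and return to real $t$. Since $q\nmid n$ when $c(n)\ne0$,
$$
\langle\Xi\rangle=\int\sigma(t)\sum_{m\le X}\sum_n\frac{\tilde c(m)\overline{c(n)}}{m^sn^{\bar s}}\Big(\mathbf 1_{m\equiv n\bmod q}-\frac{\mathbf 1_{q\nmid m}}{q-1}\Big)dt.
$$

The polynomial $M_0$ has length at most $Q^{1-\kappa}$ for some fixed $\kappa>0$. For its terms $n$, the congruence forces $m=n$, and the subtracted term contributes $Q^{-\kappa+o(1)}$. For the terms of $M_1G$, the subtracted term contributes $\lesssim Q^{-1+o(1)}X^{1/2}Q^{\delta/4}Q^{1/3}=o(1)$, by \eqref{G2}.

The off-diagonal terms of $M_1G$ contribute at most a constant times
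$$
\mathcal E(q)=\int\sigma(t)\sum_{0<|j|\le X/q}\ \sum_{l\le Q^{\delta/2}}l^{-1/2}\Big|\sum_nG_nn^{-s-ih}\,\overline{f'(ln+qj)}\Big|dt,
$$
where $f'(m)=\tilde c(m)m^{-s}\mathbf 1_{1\le m\le X}$ has norm $Q^{o(1)}$. Let $\mathcal Q$ be any set of $\lfloor Q^{40\delta}\rfloor$ primes in $(Q,2Q]$. For given $j$ and $l$, split $\mathcal Q$ according to the residue $d\in[0,l)$ of $qj$ modulo $l$. In each class the shifts $(qj-d)/l$ are distinct, and Lemma \ref{short} applies to the sequence $n\mapsto f'(ln+d)$. Hence
$$
\sum_{q\in\mathcal Q}\mathcal E(q)\lesssim Q^\delta\sum_{l\le Q^{\delta/2}}l^{1/2}Q^{36\delta+o(1)}\lesssim Q^{38\delta}.
$$
So fewer than $Q^{40\delta}$ primes have $\mathcal E(q)>Q^{-\delta}$.

There remains the diagonal $\sum_n\tilde c(n)\overline{c(n)}n^{-1-2a/\LL}$. All prime factors of these $n$ exceed $Q^\eta$, so those which are not squarefree contribute $o(1)$. For squarefree $n$ we have $c(n)=\mu(n)n^{-ih}F(\uu(n))$, and the coefficient of $e^V$ at a prime is $p^{-ih}-1$. Thus
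$$
\tilde c(n)\overline{c(n)}=F(\uu(n))\sum_{d|n}F(\uu(n/d))\prod_{p|d}(p^{ih}-1).
$$
Since $p^{ih}=e(\lambda\log p/\LL)$, Mertens' theorem shows that the diagonal tends to $\mathcal B$. This proves the claim.

\emph{The gaps.} Let $n_\chi(y)$ be the number of ordinates in $(y,y+h]$. Let $\mathcal P(x)=\frac{a/\LL}{(a/\LL)^2+x^2}$, which has integral $\pi$. Integrating \eqref{had} gives
$$
\Im V+\pi\lambda=\int\mathcal P(t-y)n_\chi(y)\,dy+O\Big(\frac{\log(2+|t|)}\LL\Big).
$$
The integral lies between $0$ and $\pi+\Delta$, where $\Delta=\int\mathcal P(t-y)(n_\chi(y)-1)_+dy$. Therefore
$$
\Im(e^{i\pi\lambda}\Xi)=|\Xi|\sin(\Im V+\pi\lambda)\ge-|\Xi|\Big(\min(1,\Delta)+O\Big(\frac{\log(2+|t|)}\LL\Big)\Big).
$$
For the primes of the claim, the mean of the left hand side tends to the negative number $\Im(e^{i\pi\lambda}\mathcal B)$. By Cauchy--Schwarz and \eqref{L2}, for large $Q$ we have $\langle\min(1,\Delta)\rangle\ge c_1$, where $c_1>0$ does not depend on $T$.

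Choose $T$ so that $\sigma$ has mass at most $c_1/2$ outside $[\frac14,\frac34]$. For $t$ in this interval, the $y\notin[\frac18,\frac78]$ contribute $\lesssim\LL^{-2}\sum_\gamma(1+\gamma^2)^{-1}\lesssim\LL^{-1}$ to $\Delta$. Since $\sigma$ is bounded, we conclude that
$$
\frac1{q}\sum_{\chi\ne\chi_0}\int_{1/8}^{7/8}(n_\chi(y)-1)_+dy\gtrsim1.
$$
The integrand counts pairs of consecutive ordinates in $(y,y+h]$, and each pair is counted on a set of measure at most $h$. So there are $\gtrsim q\LL$ gaps of length at most $h$ in $(0,1]$. Increase $\lambda$ slightly to replace $\LL$ by $\log q$, and sum the exceptions over dyadic ranges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
Now $\delta=\epsilon/40$. Let $X=Q^\alpha$ and
$$
v(x)=x^{-1/2}\check r(\log(x/X)),\qquad J(k)=\int v(x)\overline{v(x+k)}\,dx.
$$
Apply Theorem \ref{explicit} to $r(\nu)X^{i\nu}$ and move the integral to $\Im\nu=1/4$. This gives
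$$
\sum_\gamma r(\gamma)X^{i\gamma}=-\sum_n\Lambda(n)\chi(n)v(n)+O(X^{-1/4}\LL).
$$
Let $\Sigma$ be the sum over $\chi\ne\chi_0$ of the squared modulus of the left hand side, divided by $q-1$. We use orthogonality, the prime number theorem on RH, and $\mathfrak S(qj)=\mathfrak S(j)(1+O(1/q))$. The result is
\begin{equation}\label{Sigma}
\Sigma=\int|v(x)|^2\log x\,dx+\sum_{j\ne0}\mathfrak S(j)J(qj)-\frac1q\int J+\Delta_q(\alpha)+O(Q^{-1/10}).
\end{equation}
Here $\Delta_q(\alpha)=X^{-1}\sum_{0<|j|\lesssim X/Q}E(qj)$, with $W(x)=x^{-1/2}\check r(\log x)$.

The sum $\Delta_q(\alpha)$ is empty unless $X\gtrsim Q$. In that case apply Lemma \ref{primes} for each $j$, with $\eta=\epsilon/2$. The mean of $|\Delta_q(\alpha)|$ over any $K=\lceil Q^{1/3+3\epsilon/4}\rceil$ primes is at most $Q^{\delta-\epsilon/8+o(1)}=Q^{-4\delta+o(1)}$. So for each $\alpha$, fewer than $K$ primes have $|\Delta_q(\alpha)|>Q^{-\delta}$. Trivially $|\Delta_q'(\alpha)|\le Q^{\delta+o(1)}$. Taking $\alpha$ in a grid of spacing $Q^{-3\delta}$, we obtain $\Delta_q(\alpha)\lesssim Q^{-\delta}$ for all $\alpha$, outside a set of $O(KQ^{3\delta})=O(Q^{1/3+\epsilon})$ primes.

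It remains to identify the main terms. Comparing Euler products gives $\sum_{j\ge1}\mathfrak S(j)j^{-s}=\zeta(s)\zeta(1+s)A(s)$, which has residue $1$ at $s=1$. Put $\tilde J(s)=\iint v(x)\overline{v(y)}|x-y|^{s-1}dx\,dy$. By Mellin inversion,
\begin{equation}\label{mellin}
\sum_{j\ne0}\mathfrak S(j)J(qj)-\frac1q\int J=\frac1{2\pi i}\int_{(1/4)}\tilde J(s)q^{-s}\zeta(s)\zeta(1+s)A(s)\,ds.
\end{equation}
Insert $v(x)=\frac1{2\pi}\int r(\nu)X^{i\nu}x^{-1/2-i\nu}d\nu$ into $\tilde J$. We use the beta integral
$$
\int_0^\infty x^{z-1}|1-x|^{s-1}dx=\frac12\sum_\fa\frac{\Gamma_\fa(z)\Gamma_0(s)}{\Gamma_\fa(z+s)}\qquad(\Re z,\Re s>0,\ \Re(z+s)<1)
$$
with $z=1/2-i\nu$, and the functional equation $\Gamma_0(s)\zeta(s)=\zeta(1-s)$. Writing $r^*(\nu)=\overline{r(\bar\nu)}$, we find $\tilde J(s)q^{-s}\zeta(s)=\zeta(1-s)H(s)$, where
$$
H(s)=\frac1{4\pi}\sum_\fa\int r(\nu)r^*(\nu+is)X^s\frac{\Psi_\fa(\nu)}{\Psi_\fa(\nu+is)}d\nu
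$$
is holomorphic and rapidly decreasing in $|\Re s|<1/2$.

Move the integral in \eqref{mellin} to $\Re s=-1/4$. As $\zeta(1-s)\zeta(1+s)A(s)=-s^{-2}+O(1)$, the residue at $0$ is $-H'(0)$. By Plancherel's theorem,
$$
-H'(0)=\frac1{4\pi}\sum_\fa\int|r|^2\Omega_\fa-\int|v(x)|^2\log x\,dx.
$$
The second term cancels the first term of \eqref{Sigma}. By Theorem \ref{explicit}, applied to $rr^*$, the first term is the contribution of $\gamma=\gamma'$ to $\Sigma$, up to $O(\LL/q)$. Put $\nu_2=\nu_1+is$, so that $s=iu$. The left hand side in the theorem is then, up to $O(Q^{-\delta})$,
$$
\frac1{8\pi^2}\sum_\fa\int_{\mathbb R}\int_{\mathbb R-i/4}r(\nu_1)r^*(\nu_2)X^{iu}\frac{\Psi_\fa(\nu_1)}{\Psi_\fa(\nu_2)}\zeta(1-iu)\zeta(1+iu)A(iu)\,d\nu_2d\nu_1.
$$

On the right hand side of the theorem, continue $\mathcal R_q$ analytically by reading each $2\Re[\cdots]$ as the bracket plus its image under $\nu_1\leftrightarrow\nu_2$. Move $\nu_2$ to $\mathbb R-i/4$; no pole is met. One term is the integral just displayed. All the others are $O(X^{-1/4}\LL^2)$, and the theorem follows.
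\end{proof}

We end by locating the source of the exceptional sets. Lemma \ref{dilation} needs more than $P$ shifts and saves only a small power of $P$. One modulus supplies $Q^\delta$ shifts and needs a saving larger than $Q^\delta$, so the method cannot treat a modulus in isolation. The exponent $1/3$ in Theorem \ref{pair} comes from the terms of Heath-Brown's identity with three factors of equal size.

\end{document}
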